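\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\renewcommand{\S}{{\mathbb S}}
\newcommand{\Ball}{{\mathbb B}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\tP}{\widetilde{\mathbf P}}
\newcommand{\tE}{\widetilde{\mathbf E}}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cS{{\mathcal S}}
\newcommand\cW{{\mathcal W}}
\newcommand\eps{\varepsilon}
\newcommand\vs{\varsigma}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
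\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}

\begin{document}

\title{Random Lorentz gas with small scatterers:\\
diffusion on all polynomial time scales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Weak Invariance Principle for the Lorentz gas with Poisson distributed hard spherical scatterers, in every dimension $d\ge2$, when the radius $\rho$ tends to zero at unit mean free path and the time $T$ tends to infinity simultaneously. The only restriction is $T\le\rho^{-A}$, with $A$ arbitrarily large. The limit has the diffusion coefficient of the linear Boltzmann equation, and the convergence is quenched, in probability with respect to the scatterers. As a consequence we derive the heat equation on the same time scales. The earlier invariance principles of Lutsko \& T\'oth (2020) and Matthies \& Winter (2025) concern $d=3$ and stop short of $T=\rho^{-2}$.
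\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2020):} Primary 82C40, Secondary 37C83, 60F17, 60K37.

\smallskip
\noindent\textbf{Keywords.} Random Lorentz gas, small scatterers, billiards, invariance principle, Boltzmann--Grad limit.

\section{Introduction}\label{sec:intro}

This paper is about limit laws for the random Lorentz gas with small scatterers. A point particle moves with unit speed in $\R^d$, $d\ge2$. It is reflected elastically by the closed balls $O_c$ of radius $\rho$ centred at the points $c$ of a Poisson process $\omega$. The balls may overlap. The intensity of $\omega$ is
\[
\lambda=\upsilon^{-1}\rho^{1-d},\qquad \upsilon=\text{volume of the unit ball of }\R^{d-1},
\]
so that the mean free path equals one. We write $\P$ and $\E$ for the law of $\omega$ and its expectation, $\S$ for the unit sphere of $\R^d$, and $dv$ for the uniform probability measure on $\S$.

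Let $X_{q,v}(t)$ be the position at time $t$ of the particle started at $q$ with velocity $v$. If $q$ is covered by a scatterer, the particle stays at $q$. Once $\omega$ and $(q,v)$ are chosen, the motion is deterministic. The question is whether the rescaled path
\[
X^T_{q,v}(t)=\frac{X_{q,v}(Tt)-q}{\sqrt T},\qquad t\in[0,1],
\]
is close to a Brownian motion when $T$ is large.

\subsection{Recalling results as first $\rho\to0$ and then $T\to\infty$}

Gallavotti~\cite{Ga} and Spohn~\cite{Sp} showed that on bounded time intervals the trajectory converges, as $\rho\to0$, to the \emph{flight process} of the linear Boltzmann equation. A quenched version is due to Boldrighini, Bunimovich \& Sinai~\cite{BBS}. The flight process has independent exponential flight times of mean one, and its successive velocities form a Markov chain with kernel
\begin{equation}\label{eq:kernel}
\vs(v,dv')=\mathrm{const}\cdot|v-v'|^{3-d}\,dv'.
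\end{equation}
Under diffusive scaling it converges to $\sigma W$, where $W$ is a standard Brownian motion in $\R^d$ and
\begin{equation}\label{eq:sigma}
\sigma^2=\frac{d+1}{2d}.
\end{equation}
In this order of limits the particle never meets a scatterer twice.

\subsection{Recalling results in the joint limit}

For $d=3$, Lutsko \& T\'oth~\cite{LT} proved the annealed invariance principle as $\rho\to0$ and $T\to\infty$ with $T=o(\rho^{-2}|\log\rho|^{-2})$. Matthies \& Winter~\cite{MW} extended the range to $T=o(\rho^{-2}|\log\rho|^{-1})$. T\'oth~\cite{To} obtained a version that is quenched in probability for $T=o(\rho^{-1})$. For $d=2$, Basile, Nota, Pezzotti \& Pulvirenti~\cite{BNPP} derived the heat equation for slowly growing $T$.

These proofs compare the particle with the flight process throughout the time interval. Lutsko \& T\'oth explain why their coupling cannot go beyond $T=\rho^{1-d}$: from then on, recollision patterns of arbitrary complexity occur. For a lattice analogue, the mirror walk, the corresponding barrier was passed by Elboim, Gloria \& Hern\'andez~\cite{EGH}. They proved annealed diffusivity on all polynomial time scales in dimensions $d\ge4$, using that a diffusive path in such dimensions seldom meets its own past.

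For the periodic Lorentz gas, the problem of the joint limit was posed by Marklof \& T\'oth~\cite{MT}. B\'alint, Bruin \& Terhesiu~\cite{BBT} treated it in the plane, for times that grow sufficiently fast as $\rho\to0$. They approach the joint limit through the hyperbolicity of the billiard, with estimates that keep track of $\rho$. This is the starting point of the present paper.

\subsection{Main results as $\rho\to0$ and $T\to\infty$}

\begin{mthm}\label{thm:main}
Let $d\ge2$ and $A<\infty$. Let $f$ be a probability density on $\R^d\times\S$ and let $F$ be a bounded continuous function on $C([0,1],\R^d)$. If $\rho\to0$ and $T\to\infty$ in such a way that $T\le\rho^{-A}$, then, with $\sigma$ as in~\eqref{eq:sigma},
\[
\E\,\Big|\int F(X^T_{q,v})\,f(q,v)\,dq\,dv-E\,F(\sigma W)\Big|\to0 .
\]
\end{mthm}

The expectation over the scatterers stands outside the absolute value, so the theorem describes the motion in a typical frozen configuration. In Section~\ref{sec:limit} we deduce the annealed invariance principle and the heat equation, and we extend the range to $T\le M(\rho)$ for some function $M$ that grows faster than every power of $1/\rho$.

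\textbf{Comments on the range of times.} The theorem covers times at which any recollision pattern of polynomially small probability is expected to occur many times. It includes $d=2$ and $d=3$, where diffusive paths intersect themselves on all scales. We do not obtain the limit $T\to\infty$ at fixed $\rho$, and our function $M$ is not explicit.

\textbf{Comparison with the theory of dispersing billiards.} Mixing estimates for billiards, including those of~\cite{BBT}, rest on a growth lemma. For $d\ge3$ the growth lemma of B\'alint \& T\'oth~\cite{BT} assumes disjoint scatterers and a hypothesis on the complexity of the singularities. Poisson scatterers overlap and form corners and nearly closed cavities. We use no growth lemma, and we never analyse how the particle escapes from a cluster of scatterers.

\textbf{Some elements of the proof.} There are three steps.

1) A run of $2N$ flights that stay away from the singularities separates the past of the itinerary from its future, up to an error of order $\rho^{cN}$. This is a Markov approximation in the spirit of Bunimovich, Sinai \& Chernov~\cite{BSC}.

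2) The particle cannot travel far without making such a run, except with a probability smaller than any prescribed power of $\rho$. This is the main difficulty. When the particle leaves the convex hull of its past by a definite margin, it meets a fresh scatterer, and a run is then very likely. However, the hull could grow by tiny increments only. A deterministic lemma on sequences of points (Lemma~\ref{lem:peaks}) shows that there are many definite exits anyway, provided that the trajectory is read from a suitable collision, forwards or backwards. By invariance of the Liouville measure, this choice costs only a polynomial factor.

3) Runs of a special zigzag shape form the states of a Markov chain in the frozen environment. This chain satisfies a local Poincar\'e inequality uniformly in $\rho$. Together with time reversal, this gives a martingale approximation of Kipnis--Varadhan type~\cite{KV} that is uniform in time. The flight process is needed only for a number of collisions that is a power of $\log(1/\rho)$.

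\medskip
Section~\ref{sec:prelim} sets up the notation and the geometry. Steps 1) and 2) are carried out in Sections~\ref{sec:memory} and~\ref{sec:distance}, and step 3) in Sections~\ref{sec:chain} and~\ref{sec:mart}. The limit theorems are proved in Section~\ref{sec:limit}. The appendices contain estimates on Poisson configurations (Appendix~\ref{app:good}) and the comparison with the flight process (Appendix~\ref{app:kinetic}).

\section{Preliminaries on the random Lorentz gas}\label{sec:prelim}

We may take $A\ge1$ to be an integer. The following parameters are used throughout:
\begin{equation}\label{eq:constants}
\begin{cases}
\ell=\log^2(1/\rho) & \text{bound on the length of a flight,}\\
\delta=\rho^{1-1/(2d)} & \text{isolation radius; note that }\lambda\delta^d\asymp\rho^{1/2},\\
L=\lceil\rho^{-A-1}\rceil & \text{side of the torus,}\\
B=2A+4,\quad n=\lfloor\rho^{-B}\rfloor & \text{number of collisions that we follow,}\\
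N=1000B & \text{half-length of a window,}\\
\beta=1/20 & \text{exponent in Proposition~\ref{prop:tail},}\\
\eta=\rho^{\eps} & \text{distance kept from the singularities.}
\end{cases}
\end{equation}
The exponent $\eps=\eps(d,A)\in(0,\frac1{100d})$ is fixed in Lemma~\ref{lem:cyl}.

\medskip\noindent
{\bf Notation:} We write $f\ll g$ or $f=O(g)$ if $|f|\le Cg$, and $f\asymp g$ if $f\ll g\ll f$. Constants may depend on $d$ and $A$, but not on $\rho$ or $\omega$. The radius $\rho$ is always assumed sufficiently small. The ball with centre $x$ and radius $r$ is $\Ball(x,r)$.

\subsection{Good configurations}

It suffices to prove Theorem~\ref{thm:main} for continuous $f$ with compact support. Up to time $T$ the particle then stays in $\Ball(0,L/3)$. We may therefore replace $\omega$ by a Poisson process on the torus $\R^d/L\Z^d$, and we do so from now on. Trajectories are lifted to $\R^d$.

Points of $\omega$ are called \emph{centres}. A centre is \emph{isolated} if no other centre lies within distance $\delta$ of it. Two centres are \emph{linked} if both are isolated and no third centre lies within $3\rho$ of the segment joining them. The next lemma is proved in Appendix~\ref{app:good}.

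\begin{lemma}\label{lem:good}
There are constants $C$, $M_0$ and $\kappa\in(0,1)$ such that, with probability at least $1-\rho$, the configuration $\omega$ is \emph{good} in the following sense.
\begin{itemize}
\item[(G1)] Every ball of radius $r\le3\ell$ contains at most $C\lambda r^d+\ell$ centres. Every segment of length $\ell$ has at most $C\lambda\delta^{d-1}\ell$ centres within distance $2\delta$.
\item[(G2)] Every unit ball contains at most $\rho^{1/3}\lambda$ non-isolated centres.
\item[(G3)] Every ball of radius $\ell\delta$ contains at most $M_0$ centres.
\item[(G4)] Every segment of length $\ell$ meets the interior of a scatterer.
\item[(G5)] Every ball $Z$ with radius in $[\rho^{1/(10d)},1]$ contains at most $1.1\lambda|Z|$ centres, and at least $0.9\lambda|Z|$ isolated ones. If $a$ is an isolated centre and $Z\subset\{x:\kappa/2\le|x-a|\le2\kappa\}$, then at least $0.7\lambda|Z|$ centres in $Z$ are linked to $a$.
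\end{itemize}
\end{lemma}

Properties (G1) and (G2) survive the removal of a centre.

\subsection{The collision map}

Collision $j$ takes place at $q_j\in\partial O_{c_j}$, with normal $\nu_j=(q_j-c_j)/\rho$, outgoing velocity $v_j$ and $\cos\phi_j=\nu_j\cdot v_j$. Flight $j$ is the segment $[q_j,q_{j+1}]$, of length $\tau_j$. The sequence $(c_j)_{j\in\Z}$ is the \emph{itinerary}. The collision map preserves the measure
\[
d\mu_\omega=L^{-d}\cos\phi_0\,dq_0\,dv_0
\]
on outgoing vectors based at uncovered points of the spheres. So does time reversal, which reverses the itinerary. Almost no orbit meets a tangency or an intersection of two spheres, and $\sum_{j\ge0}\tau_j=\infty$ almost everywhere by Poincar\'e recurrence. A fully uncovered sphere has mass $(\lambda L^d)^{-1}$, and $\int\tau_0\,d\mu_\omega\le1$. We put
\[
\bP(d\omega,dq_0,dv_0)=1_{\{\omega\text{ good}\}}\,\P(d\omega)\,\mu_\omega(dq_0,dv_0).
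\]
This is an invariant measure of total mass at most one.

We use the Mecke formula $\E\sum_{b\in\omega}G(\omega,b)=\lambda\int\E\,G(\omega\cup\{b\},b)\,db$, valid for $G\ge0$, and its iterates~\cite[Chapter 4]{LP}. If a particle with velocity $v$ hits $O_b$ after time $t$ and leaves it with velocity $v'$, then $(t,v')$ determines $b$, and
\begin{equation}\label{eq:db}
\lambda\,db=dt\,\vs(v,dv').
\end{equation}
Under $\vs(v,\cdot)$, the set $\{|v'-v|<s\}$ has measure $O(s^2)$, and every cap of radius $s$ has measure $O(s)$.

The distance of flight $j$ from the singularities is measured by
\[
h_j=\min\Big\{\tau_j,\ \cos\phi_j,\ \cos\phi_{j+1},\ \rho^{-1}\min_{c\ne c_j,c_{j+1}}\dist([q_j,q_{j+1}],O_c)\Big\}.
\]
Flight $j$ is \emph{regular} if $h_j\ge\eta$ and both $c_j$ and $c_{j+1}$ are isolated.

\begin{lemma}\label{lem:h}
For $0<s<1$ we have $\bP(h_0<s)\ll\ell^2s$.
\end{lemma}

\begin{proof}
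Apply the Mecke formula to $c_0$ and $c_1$, and drop the condition that the flight is unobstructed. By~\eqref{eq:db} and (G4), the law of $(\tau_0,v_1)$ is then dominated by $1_{[0,\ell]}\,dt\,\vs(v_0,dv_1)$. So the first three terms of $h_0$ contribute $O(\ell s)$. The last term is below $s$ only if a third centre lies in a region of volume $O(\ell\rho^{d-1}s)$.
\end{proof}

\subsection{Hyperbolicity}

Given centres $c_1,\dots,c_{k-1}$ and endpoints $q_0,q_k\in\R^d$, a \emph{string} is a shortest polygon $q_0q_1\dots q_k$ with $q_j\in O_{c_j}$ for $0<j<k$. This is a convex minimisation problem. With $\tau_j$ and $\nu_j$ defined as above, a polygon is a string exactly when there are vectors $|v_j|\le1$ and numbers $\alpha_j\ge0$ with
\begin{equation}\label{eq:string}
q_{j+1}-q_j=\tau_jv_j,\qquad v_j-v_{j-1}=\alpha_j\nu_j,\qquad \alpha_j(1-|\nu_j|)=0 .
\end{equation}
A string is a \emph{ray} if all $\tau_j$ and $\alpha_j$ are positive. It then obeys the law of reflection, and $\alpha_j=2\cos\phi_j$. Pieces of billiard orbits are the rays that are not obstructed by any scatterer.

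The description of orbits as shortest paths is familiar from~\cite{BFK}. The next lemma is a two-point version of the monotone quadratic form of~\cite{Wo}.

\begin{lemma}\label{lem:mono}
Let $(q_j)$ be a ray and $(\tilde q_j)$ a string through the same balls. Put
$\cQ_j^-=(\tilde q_j-q_j)\cdot(\tilde v_{j-1}-v_{j-1})$ and
$\cQ_j^+=(\tilde q_j-q_j)\cdot(\tilde v_j-v_j)$. Then
\[
\cQ_j^+-\cQ_j^-\ge\frac{\alpha_j}{2\rho}|\tilde q_j-q_j|^2,\qquad
\cQ_{j+1}^--\cQ_j^+\ge\frac{\tau_j}{2}|\tilde v_j-v_j|^2 .
\]
Consequently $\cQ_{j+1}^--\cQ_j^-\ge\sqrt{\alpha_j\tau_j/\rho}\,|\cQ_j^+|$, and a ray through given balls is determined by its endpoints.
\end{lemma}

\begin{proof}
By~\eqref{eq:string}, the two differences equal $\rho(\alpha_j+\tilde\alpha_j)(1-\nu_j\cdot\tilde\nu_j)$ and $(\tau_j+\tilde\tau_j)(1-v_j\cdot\tilde v_j)$. Now use $1-x\cdot y\ge\frac12|x-y|^2$ for $|x|,|y|\le1$. The third inequality follows by adding the first two. If the endpoints agree, then $\cQ_0^+=\cQ_k^-=0$, so all the differences vanish.
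\end{proof}

We recall the formulas for the curvature of a wave front~\cite{SC}. Along a ray, the front emitted from the point $q_0$ has curvature matrices $\Omega_j^-$ and $\Omega_j^+$ just before and after collision $j$, where
\begin{equation}\label{eq:riccati}
\Omega_1^-=\frac{I-v_0v_0^\top}{\tau_0},\qquad
\Omega_j^+=R_j\Omega_j^-R_j+\Theta_j,\qquad
\Omega_{j+1}^-=\Omega_j^+(I+\tau_j\Omega_j^+)^{-1},
\end{equation}
\[
R_j=I-2\nu_j\nu_j^\top,\qquad
\Theta_j=\frac2\rho\Big(\cos\phi_j\,I-v_j\nu_j^\top-\nu_jv_j^\top+\frac{\nu_j\nu_j^\top}{\cos\phi_j}\Big).
\]
These are symmetric $d\times d$ matrices. They satisfy $0\le\Omega_j^-\le1/\tau_{j-1}$, $\Omega_j^+v_j=0$, and
\begin{equation}\label{eq:eigen}
\frac{\alpha_j}{\rho}\le\Omega_j^+\le\frac4{\rho\alpha_j}+\frac1{\tau_{j-1}}\quad\text{on }v_j^\perp .
\end{equation}
The cross-section of the beam at $q_k$, per unit solid angle at $q_0$, is
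\begin{equation}\label{eq:J}
\cJ=\tau_0^{d-1}\prod_{j=1}^{k-1}\det(I+\tau_j\Omega_j^+).
\end{equation}
Let $[w]$ be the set of orbits with $(c_0,\dots,c_k)=w$. By Lemma~\ref{lem:mono}, $(q_0,q_k)$ are coordinates on $[w]$, and in these coordinates
\begin{equation}\label{eq:density}
d\mu_\omega=C_d\,L^{-d}\,\frac{\cos\phi_0\cos\phi_k}{\cJ}\,dq_0\,dq_k .
\end{equation}

\subsection{Windows and their measures}

The \emph{window} at index $j$ is the word $U_j=(c_{j-N},\dots,c_{j+N})$. A word with $2N+1$ letters is \emph{open} if it is the itinerary of \emph{some} piece of orbit made of $2N$ regular flights. Any two segments joining the same two consecutive balls of an open word have directions within $O(\rho/\eta)$ of each other. Hence every orbit with $U_0$ open satisfies
\begin{equation}\label{eq:open}
\tau_j\ge\eta/2,\qquad \alpha_j\ge\eta,\qquad \alpha_j\tau_j/\rho\ge\rho^{-1/2}\qquad(|j|<N).
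\end{equation}

Let $\cC=\Ball(\kappa e_1,\kappa/10)$, where $e_1$ is the first basis vector. A word $(c_0,\dots,c_{2k})$ is a \emph{zigzag} if consecutive letters are linked and $c_{j+1}-c_j\in(-1)^j\cC$ for all $j$. The reverse of a zigzag is a zigzag. We call $j$ an open index, or a zigzag index, if $U_j$ is open, or a zigzag. Let $\cS$ be the event that $0$ is a zigzag index. For $z\in\Z^d/L\Z^d$, let $\cW_z$ be the set of zigzags with $2N+1$ letters whose middle letter lies in $z+[0,1)^d$.

\begin{lemma}\label{lem:cyl}
Let $\omega$ be good.
\begin{itemize}
\item[(a)] Zigzag windows are open. A zigzag $w$ with $k\in\{2N+1,2N+3\}$ letters satisfies $\mu_\omega[w]\asymp L^{-d}\lambda^{-k}$. Moreover $\#\cW_z\asymp\lambda^{2N+1}$ and $\mu_\omega(\cS)\asymp1$.
\item[(b)] If $\eps$ is small enough, then for every open word $U$,
\[
\mu_\omega(2N+2\text{ is a zigzag index}\mid U_0=U)\ge\rho^{\beta/4}.
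\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Every string along $w$ is a ray with $\tau_j\asymp1$ and $\alpha_j\asymp1$. So $\cJ\asymp\lambda^{k-2}$ by~\eqref{eq:eigen}. Its segments stay at distance at least $\rho$ from all other scatterers. Call an endpoint \emph{central} if it lies within $\rho/10$ of the point of its sphere that faces the neighbouring letter. With central endpoints the ray is a piece of orbit with regular flights. The estimate of $\mu_\omega[w]$ follows from~\eqref{eq:density}. By (G1) and (G5) there are $\asymp\lambda$ choices for the middle letter and for each further letter.

(b) Fix a regular piece of orbit $q_{-N},\dots,q_N$ with itinerary $U$ and final outgoing velocity $v_N$. Fix $u\in\S$ at distance at least $1$ from both $v_N$ and $e_1$. Extend $U$ to a word $w$ by successively linked centres
\[
c_{N+1}\in\Ball(c_N+\kappa v_N,\eta^3),\qquad c_{N+2}\in\Ball(c_{N+1}+\kappa u,\kappa/10),
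\]
and then by a zigzag $(c_{N+2},\dots,c_{3N+2})$. By (G5) there are $\gg\eta^{3d}\lambda^{2N+2}$ such extensions.

Take a string along $w$ whose first endpoint lies on $\partial O_{c_{-N}}$ within $\eta^2\rho$ of $q_{-N}$, and whose last endpoint is central. Its velocities up to index $N$ differ from those of the fixed orbit by $O(\eta^3)$. Since $\nu_j=(v_j-v_{j-1})/\alpha_j$, its vertices up to index $N$ differ by $O(\eta^2\rho)$. So its first $2N$ segments are unobstructed. The remaining segments join linked balls, and their turning angles are bounded below. Thus the string is a piece of orbit.

Now~\eqref{eq:eigen}--\eqref{eq:open} and $\ell\le1/\eta$ give
\[
\mu_\omega[w]\ge\eta^{C_1}L^{-d}\lambda^{-4N-3},\qquad
\mu_\omega[U]\le\eta^{-C_1}L^{-d}\lambda^{-2N-1},
\]
where $C_1$ depends on $d$ and $N$, but not on $\eps$. We fix $\eps$ with $(2C_1+3d)\eps<\beta/4$.
\end{proof}

\section{Loss of memory across an open window}\label{sec:memory}

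Condition $\mu_\omega$ on $U_0=U$, and consider the words $(c_{-n},\dots,c_N)$ and $(c_{-N},\dots,c_n)$. Let $e_\omega(U)$ be the total variation distance between their joint law and the product of their laws.

\begin{prop}\label{prop:markov}
We have $\displaystyle\int_{\{U_0\text{ open}\}}e_\omega(U_0)\,d\bP\ll\rho^{8B}$.
\end{prop}

\begin{proof}
Put $s=\rho^{10B}$, and call an orbit \emph{tame} if $h_j\ge s$ for $-n\le j<n$. By Lemma~\ref{lem:h}, the orbits that are not tame have $\bP$-measure $O(\rho^{8B})$.

Fix a good $\omega$ and an open $U$. Describe an orbit with $U_0=U$ by
\[
z_-=(q_{-n},c_{-n},\dots,c_{-N-1}),\qquad z_+=(c_{N+1},\dots,c_n,q_n).
\]
Let $p(z_-,z_+)$ be their conditional density with respect to the product of surface and counting measures. It is proportional to~\eqref{eq:density} where an orbit exists, and is zero elsewhere. We show that any two tame orbits $q=(z_-,z_+)$ and $q'=(z_-',z_+')$ satisfy
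\begin{equation}\label{eq:swap}
p(z_-,z_+')\,p(z_-',z_+)\ge(1-\rho^{8B})\,p(z_-,z_+)\,p(z_-',z_+').
\end{equation}

{\bf The spliced orbit exists.} Let $\tilde q$ be a string with data $(z_-,U,z_+')$. Apply Lemma~\ref{lem:mono} to $q$ and $\tilde q$ on $[-n,N]$. We have $\cQ_{-n}^+=0$, so all the $\cQ_j^\pm$ are non-negative. Also $\cQ_N^-\le4\rho$. By~\eqref{eq:open}, $\cQ_j^-\le\rho^{1/4}\cQ_{j+1}^-$ for $|j|<N$. Hence $\cQ^-_{N/2+2}\le\rho^{N/8}$. The same lemma and tameness now give
\begin{equation}\label{eq:close}
|\tilde q_j-q_j|+|\tilde v_j-v_j|\le\zeta:=\rho^{N/16-6B}\qquad(-n\le j\le N/2+1).
\end{equation}
By time reversal, $\tilde q$ is equally close to $q'$ for $j\ge-N/2-1$. As $\zeta=o(\rho s)$, the string $\tilde q$ is a piece of orbit with all $\tilde h_j\ge s/2$.

{\bf Comparing curvatures.} Consider two pieces of orbit with all $h_j\ge s/2$ that are $\zeta$-close at collisions $j$ and $j+1$. By~\eqref{eq:riccati},
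\begin{equation}\label{eq:plus}
\|\Omega_j^+-\tilde\Omega_j^+\|\le\|\Omega_j^--\tilde\Omega_j^-\|+O(\rho^{-2}s^{-2}\zeta).
\end{equation}
Drop the index $j$, write $\Omega=\Omega^+$, and put $G_\tau(\Omega)=\Omega(I+\tau\Omega)^{-1}$. Then
\[
G_\tau(\Omega)-G_\tau(\tilde\Omega)=(I+\tau\Omega)^{-1}(\Omega-\tilde\Omega)(I+\tau\tilde\Omega)^{-1}.
\]
By~\eqref{eq:eigen}, the first factor is $vv^\top$ plus a matrix of norm at most $(1+\alpha\tau/\rho)^{-1}$. Since $\Omega v=\tilde\Omega\tilde v=0$, the part $vv^\top$ contributes $v(\tilde v-v)^\top G_\tau(\tilde\Omega)$, of norm at most $\zeta/\tau$. Moreover, $\|G_\tau(\tilde\Omega)-G_{\tilde\tau}(\tilde\Omega)\|\le|\tau-\tilde\tau|/(\tau\tilde\tau)$. Altogether,
\begin{equation}\label{eq:contract}
\|\Omega_{j+1}^--\tilde\Omega_{j+1}^-\|\le\frac{\|\Omega_j^--\tilde\Omega_j^-\|}{1+\alpha_j\tau_j/\rho}+O(\rho^{-2}s^{-2}\zeta).
\end{equation}

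We iterate~\eqref{eq:contract} for the pair $q,\tilde q$ from index $-n+1$, where the difference is $O(s^{-2}\zeta)$. We also iterate it for the pair $q',\tilde q$ from index $-N/2$. There the difference is $O(1/s)$, and by~\eqref{eq:open} it is reduced by a factor $\rho^{N/4}$ on the way to index $0$. Thus, up to $O(n\rho^{-2}s^{-2}\zeta)$, the curvatures of $\tilde q$ agree with those of $q$ for $j<0$ and with those of $q'$ for $j\ge0$.

{\bf Comparing densities.} The logarithm of~\eqref{eq:density} is a sum of $O(n)$ terms, one for each factor. For non-negative matrices $G,\tilde G$ we have $|\log\det(I+G)-\log\det(I+\tilde G)|\le d\|G-\tilde G\|$. Hence the terms of $\tilde q$ with $j<0$ match those of $q$, and its terms with $j\ge0$ match those of $q'$. The total error is
\[
O(n^2\ell\rho^{-2}s^{-2}\zeta)=o(\rho^{8B}).
\]
The same holds for $(z_-',z_+)$ with $q$ and $q'$ interchanged. This proves~\eqref{eq:swap}.

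Let $t_U$ be the conditional probability of not being tame, and let $p_\pm$ be the marginals of $p$. Integrating~\eqref{eq:swap} over tame $q'$ gives
$p_-(z_-)p_+(z_+)\ge(1-\rho^{8B})(1-t_U)\,p(z_-,z_+)$ for tame $q$. Therefore $e_\omega(U)\le\rho^{8B}+2t_U$, and it remains to integrate.
\end{proof}

\section{The distance between windows}\label{sec:distance}

Let $j_+$ be the first positive zigzag index, and let $D=\diam\{q_0,\dots,q_{j_+}\}$. This section proves the following estimate.

\begin{prop}\label{prop:tail}
We have $\bP(\cS\cap\{D>\rho^{-\beta}\})\ll\rho^{B}$.
\end{prop}

\subsection{Peaks of a sequence of points}

For a finite set $E\subset\R^d$, let $\gamma_E(x)$ be the measure of the set of $u\in\S$ for which $x$ is the unique maximiser of $y\mapsto u\cdot y$ on $E$. Then $\gamma_E$ is a probability measure on $E$, and
\begin{equation}\label{eq:gamma}
\gamma_{E'}(x)\le\gamma_E(x)\qquad\text{if }x\in E\subset E'.
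\end{equation}
Given $\theta\in(0,\frac12)$, we call $x$ a \emph{peak} of $E$ if $\gamma_E(x)\ge\theta$.

\begin{lemma}\label{lem:peaks}
For every $m\ge1$ there is $\theta=\theta(m,d)>0$ with the following property. Let $x_0,\dots,x_k\in\R^d$ satisfy $|x_{j+1}-x_j|\le1$ and have diameter at least $4^{2m+1}$. Then the sequence can be read from some index, either forwards or backwards, so that at least $m$ of the subsequent terms are new points and are peaks of the set read so far.
\end{lemma}

The use of a hierarchy of thresholds below was suggested by the bound on reachable configurations in the East model~\cite{CDG}.

\begin{proof}
For an interval $I$ of indices, write $x(I)=\{x_j:j\in I\}$ and $\gamma_I=\gamma_{x(I)}$. Build $I$ from the empty set by adding one index at a time, at either end. An addition \emph{counts} if it brings a new point that is a peak of the enlarged set. The \emph{rank} of $I$ is the largest possible number of additions that count. Rank is monotone under inclusion, and~\eqref{eq:gamma} gives:
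\begin{itemize}
\item[(i)] the number of peaks of $I$ is at most its rank;
\item[(ii)] if $J\subset I$ and the two ranks are equal, then every peak of $I$ lies in $x(J)$.
\end{itemize}
Let $e(I)$ be the $\gamma_I$-mass of the points that are not peaks.

\smallskip
{\bf Claim.} \emph{If $I$ has rank at most $r$, then $e(I)\le e_r(\theta)$, where $e_r(\theta)\to0$ as $\theta\to0$.}

\smallskip
For $r=1$ the set $x(I)$ is a single point. Let $I$ have rank $r\ge2$, and assume the claim for $r-1$. Starting from the left, split $I$ into consecutive intervals $J_1,J_2,\dots$, each as short as possible subject to having rank $r$. Attach any remainder to the last one. Each $J_i$, and each $J_i\cup J_{i+1}$, has rank $r$ and is a union of at most five intervals of smaller rank. By~\eqref{eq:gamma} and (i), its value of $e$ is at most
\[
s=5(e_{r-1}(\theta)+r\theta).
\]
Write $\gamma_i=\gamma_{J_i}$. By (ii) and~\eqref{eq:gamma}, both $\gamma_i$ and $\gamma_{i+1}$ dominate the restriction of $\gamma_{J_i\cup J_{i+1}}$ to its peaks. So they differ by at most $s$ at every point.

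Put $s_l=(10r)^{r+1-l}s$ for $1\le l\le r+1$. Let $l$ be maximal such that some $\gamma_{i_0}$ has $l$ points of mass at least $s_l$, and let $\cA$ be a set of $l$ such points. By (i), $1\le l\le r$ when $\theta$ is small. Note that $\gamma_\cA\ge s_l$ on $\cA$.

Suppose that $\gamma_i\ge s_{l+1}$ on $\cA$ for some $i$. By maximality of $l$, every other point has mass below $s_{l+1}$. Hence
\begin{equation}\label{eq:outside}
\gamma_i(\R^d\setminus\cA)\le rs_{l+1}+s\le s_l/2 .
\end{equation}
It follows that $\gamma_i\ge\gamma_\cA-s_l/2\ge s_l/2$ on $\cA$, and so $\gamma_{i\pm1}\ge s_l/2-s\ge s_{l+1}$ on $\cA$. By induction from $i_0$, \eqref{eq:outside} holds for all $i$.

Thus each $x\in x(I)$ beats all points of $\cA$ on a set of directions of measure at most $s_1$. Suppose that it does so at a direction $u$ whose distance from every hyperplane $(a-a')^\perp$, $a\ne a'\in\cA$, exceeds $t$. On the cap of radius $t$ around $u$, a single $a\in\cA$ is the maximiser over $\cA$, and $x$ beats $a$ on at least half of this cap. So $t^{d-1}\le Cs_1$. All directions whose maximiser over $x(I)$ lies outside $\cA$ are therefore close to one of at most $r^2$ hyperplanes. This gives
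\[
e(I)\le Cr^2s_1^{1/(d-1)}+r\theta,
\]
and proves the claim.

\smallskip
Choose $\theta$ so that $e_{2m}(\theta)$ is less than the measure of a cap of angular radius $\pi/3$. Suppose that $[0,k]$ has rank at most $2m$. For $0\le i\le2m$, let $I_i$ be the shortest initial interval that reaches distance $4^i$ from $x_0$. Its points are within $2\cdot4^i$ of $x_0$. The last point of $I_{i+1}$ beats all of them on a cap of angular radius $\pi/3$. By the claim, $I_{i+1}$ has a peak outside $x(I_i)$. By (ii) the ranks increase strictly, so $I_{2m}$ has rank at least $2m+1$. This is a contradiction.

Hence $[0,k]$ can be built with at least $2m+1$ additions that count. At least $m$ of them are on the same side of the first index added. By~\eqref{eq:gamma}, they still count when we read from that index in that direction only.
\end{proof}

\subsection{Exits from the convex hull of the past}

We first show that a collision with a fresh scatterer is usually followed by $2N$ regular flights, whatever the rest of the configuration is.

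\begin{lemma}\label{lem:source}
There is $a>0$ with the following property. Let $\omega$ satisfy (G1) and (G2), let $\dist(y,\omega)>2\delta$, and let $v^-\in\S$. Put $b(v)=y-\rho(v-v^-)/|v-v^-|$. Consider the first $2N$ flights from $(y,v)$ in the configuration $\omega\cup\{b(v)\}$. The set of $v$ for which they all have length at most $\ell$, but are not all regular, has $\vs(v^-,\cdot)$-measure at most $\rho^{2a}$.
\end{lemma}

\begin{proof}
Write $g(x)=(\rho/|x|)^{d-1}$. By a dyadic decomposition, (G1) and (G2) give, for every point $z$ and $\eta\le r\le2\ell$,
\begin{equation}\label{eq:sums}
\sum_{\substack{c\in\omega\\ \delta\le|c-z|\le r}}g(c-z)\ll r+\ell\Big(\frac\rho\delta\Big)^{d-1}\ll r,
\qquad
\sum_{\substack{c\text{ not isolated}\\ \eta\le|c-z|\le2\ell}}g(c-z)\ll\frac{\ell^d\rho^{1/3}}{\eta^{d-1}}\ll\eta .
\end{equation}
Put $\eta_i=\eta^{(2d)^{i-2N}}$ for $1\le i\le2N$. These numbers decrease to $\eta_{2N}=\eta$, and $\prod_{k<i}\eta_k^{d-1}\ge\eta_i^{1/2}$.

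Call the $i$-th flight \emph{fine} if
\begin{itemize}
\item its length is at least $\eta_i$;
\item it ends on an isolated scatterer of $\omega$, with $\cos\phi\ge\eta_i$;
\item it keeps distance $\eta_i\rho$ from the scatterers of $\omega$ that it does not join;
\item it keeps distance $3\rho$ from $y$, in case $i\ge2$.
\end{itemize}
If all $2N$ flights are fine and $|v-v^-|\ge2\eta$, then they are regular in $\omega\cup\{b(v)\}$.

Suppose that the $i$-th flight is the first that is not fine. Let $c_1,\dots,c_{i-1}$ be the centres hit before it, and put $c_0=y$. The flight comes within $3\rho$ of a point $c_i\in\omega\cup\{y\}$, with $\delta\le|c_i-c_{i-1}|\le2\ell$, for which one of the following holds:
\begin{itemize}
\item[(1)] the line of the flight passes $c_i$ at a distance between $(1-\eta_i)\rho$ and $(1+\eta_i)\rho$;
\item[(2)] $c_i=y$, or $c_i$ is not isolated, or $|c_i-c_{i-1}|\le2\eta_i$.
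\end{itemize}
Follow this line to the hyperplane through $c_i$ orthogonal to $c_i-c_{i-1}$. The line makes an angle $O(\rho/\delta)$ with the normal. So the crossing point lies in a fixed set of area $O(\eta_i\rho^{d-1})$ in case (1), and of area $O(\rho^{d-1})$ in case (2).

For given $c_1,\dots,c_i$, the map from $v$ to the crossing point is injective by Lemma~\ref{lem:mono}. By~\eqref{eq:eigen} and~\eqref{eq:J}, its Jacobian is
\[
\gg\rho^{d-1}\prod_{k<i}\eta_k^{d-1}\prod_{k\le i}g(c_k-c_{k-1})^{-1}.
\]
Now sum over $c_i,c_{i-1},\dots,c_1$ using~\eqref{eq:sums}. Each sum is $O(\ell)$, and in case (2) the sum over $c_i$ is $O(\eta_i)$. Hence the exceptional velocities form a set $V$ of uniform measure
\[
|V|\ll\ell^{2N}\sum_i\eta_i^{1/2}\ll\eta_1^{1/3}.
\]
Take $s=\eta_1^{1/(6d)}\ge2\eta$. By~\eqref{eq:kernel}, the set $V\cup\{|v-v^-|<s\}$ has $\vs(v^-,\cdot)$-measure $O(s^2+s^{-d}|V|)$. This is bounded by a positive power of $\rho$.
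\end{proof}

Call $j\ge0$ an \emph{exit} if $q_{j+1}$ is at distance more than $5\delta$ from the convex hull of $q_0,\dots,q_j$. Let $j_1$ be the first exit, and let $j_{i+1}$ be the first exit that is at least $j_i+2N+1$. Let $E_k$ be the event that
\begin{itemize}
\item $j_1,\dots,j_k$ exist;
\item flights $0,\dots,j_k+2N$ have length at most $\ell$ and stay within $1/\rho$ of $q_0$;
\item for each $i\le k$, one of the flights $j_i+1,\dots,j_i+2N$ is not regular.
\end{itemize}

\begin{lemma}\label{lem:exits}
We have $\bP(E_k)\le\rho^{ak}$ for all $k\ge1$.
\end{lemma}

\begin{proof}
Define $\bP'\ge\bP$ in the same way as $\bP$, but require only (G1) and (G2). Let $E_0$ be the whole space. We show that $\bP'(E_k)\le\rho^a\bP'(E_{k-1})$.

Apply the Mecke formula to the centre $b=c_{j_k+1}\ne c_0$. Adding a ball can only shrink the uncovered part of the other spheres. So, writing $x=(q_0,v_0)$,
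\[
\bP'(E_k)\le\int\bP'(d\omega,dx)\int\lambda\,db\;
1\{(\omega\cup\{b\},x)\in E_k,\ c_{j_k+1}=b\}.
\]
Suppose that the indicator equals one, and put $j=j_k$. The point $b$ is at distance more than $4\delta$ from the convex hull of $q_0,\dots,q_j$. So are its periodic copies, because $L\ge\rho^{-2}$. Removing $b$ therefore changes neither the orbit up to $(q_j,v_j)$ nor the regularity of any flight before flight $j$. In particular $(\omega,x)\in E_{k-1}$.

Removing $b$ makes flight $j$ longer. The distance to the hull is convex along this flight and vanishes at its start, so $j$ remains an exit. Hence $j=j_k(\omega,x)$, and \emph{$j$, $q_j$ and $v_j$ do not depend on $b$}.

By~\eqref{eq:db}, the inner integral is an integral against $dt\,\vs(v_j,dv)$ over $t\in[0,\ell]$ and $v\in\S$. Put $y=q_j+tv_j$. By (G1), the values of $t$ with $\dist(y,\omega)\le2\delta$ have measure $O(\lambda\delta^d\ell)=O(\ell\rho^{1/2})$. For all other $t$, Lemma~\ref{lem:source} applies. So the inner integral is $O(\ell\rho^{1/2}+\ell\rho^{2a})$. We may assume $a<1/4$, and then this is at most $\rho^a$.
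\end{proof}

\begin{prop}\label{prop:open}
There is a constant $K_0$ such that the following holds outside a set of $\bP$-measure $\rho^{2B}$. Every piece $q_i,\dots,q_j$ with $0\le i<j\le n$ and diameter at least $K_0\ell$ contains $2N$ consecutive regular flights.
\end{prop}

\begin{proof}
Fix $k$ with $ak\ge4B$. Put $m=(2N+1)(k+1)$ and $K_0=4^{2m+2}$, and take $\theta$ from Lemma~\ref{lem:peaks}. Let $K_1$ be a large constant, chosen below in terms of $\theta$.

{\bf Grouping the centres.} Call a non-empty set $G\subset\omega$ \emph{separated} if $\diam G\le\ell\delta$ and
\[
\dist(G,\omega\setminus G)\ge K_1(\diam G+\delta).
\]
Every centre $c$ lies in such a set. Indeed, put $r_i=(4K_1)^i\delta$. By (G3), one of the annuli $r_i<|x-c|\le r_{i+1}$ with $0\le i<M_0$ contains no centre, and the centres within distance $r_i$ of $c$ form a separated set. Two separated sets that intersect are nested. So the maximal ones partition $\omega$. We call them \emph{groups}, and we choose a representative in each.

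Let $x_j$ be the representative of the group of $c_j$. Whenever $x_i\ne x_j$,
\begin{equation}\label{eq:rep}
|x_i-x_j|\ge K_1\max\{\delta,\ |q_i-x_i|,\ |q_j-x_j|\}.
\end{equation}

{\bf New peaks give exits.} Suppose that $x_j$ is a new point and a peak of $\{x_0,\dots,x_j\}$. Let $u$ be the average of the directions for which $x_j$ is the maximiser, so $|u|\le1$. These directions form a set of measure at least $\theta$. For a unit vector $e$, the band $\{u'\in\S:0\le u'\cdot e\le t\}$ has measure at most $Ct$. Hence there is $c>0$, depending only on $d$, such that
\[
u\cdot(x_j-x_i)\ge c\,\theta\,|x_j-x_i|\qquad(0\le i<j).
\]
Choose $K_1\ge8/(c\theta)$. By~\eqref{eq:rep}, $u\cdot(q_j-q_i)\ge6\delta$ for all $i<j$. So $j-1$ is an exit.

{\bf Conclusion.} Suppose that some piece violates the statement. Shorten it so that its diameter lies between $K_0\ell$ and $(K_0+1)\ell$. Apply Lemma~\ref{lem:peaks} to the points $x_j/(2\ell)$ of the piece. The orbit restarted at a suitable collision, forwards or backwards, then has $m$ exits within the piece. Its exits $j_1,\dots,j_{k+1}$ therefore lie in the piece, and the restarted orbit belongs to $E_k$.

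There are at most $2(n+1)$ choices of collision and direction. By invariance of $\bP$ and Lemma~\ref{lem:exits}, the total measure is at most $2(n+1)\rho^{4B}\le\rho^{2B}$.
\end{proof}

\subsection{From open windows to zigzags}

\begin{proof}[Proof of Proposition~\ref{prop:tail}]
By Kac's lemma, $\bP(\cS\cap\{j_+>n/2\})\le2/n$. So we may assume that $j_+\le n/2$ and that the conclusion of Proposition~\ref{prop:open} holds.

Let $i_1$ be the first positive open index, and let $i_{l+1}$ be the first open index that is at least $i_l+2N+2$. Let $F_l$ be the event that $i_l\le n/2$ and that none of $i_1+2N+2,\dots,i_l+2N+2$ is a zigzag index. If $D>\rho^{-\beta}$, then $q_0,\dots,q_{j_+}$ splits into $\gg\rho^{-\beta}/\ell$ pieces of diameter at least $K_0\ell$. Each of them has an open index in its interior. Hence $F_k$ occurs for $k=\lfloor\rho^{-\beta/2}\rfloor$.

The event $F_{l-1}\cap\{i_l=i\}$ is determined by $\omega$ and $c_{-N},\dots,c_{i+N}$. We apply Proposition~\ref{prop:markov} and Lemma~\ref{lem:cyl}(b) at index $i$, and sum over $i\le n/2$. This gives
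\[
\bP(F_l)\le(1-\rho^{\beta/4})\bP(F_{l-1})+O(n\rho^{8B}).
\]
Therefore $\bP(F_k)\le\exp(-k\rho^{\beta/4})+O(kn\rho^{8B})\ll\rho^B$.
\end{proof}

\section{The Markov chain of zigzag windows}\label{sec:chain}

\subsection{Approximation by a Markov chain}

Let $\bP_*=\bP(\,\cdot\mid\cS)$, with expectation $\bE_*$. Let $Y_i$, $i\in\Z$, be the successive zigzag windows of the orbit, with $Y_0=U_0$. Let $t_i$ be the time of the middle collision of $Y_i$, with $t_0=0$. Given $\omega$, the sequence $(Y_i)$ is stationary and takes finitely many values.

Define a second measure $\tP$, with expectation $\tE$, as follows. The configuration $\omega$ has the same law as under $\bP_*$. Given $\omega$, the sequence $(Y_i)$ is the stationary Markov chain for which $(Y_0,Y_1)$ has the same law as under $\bP_*$. We write $P$ for its transition matrix and $E_\omega=\tE(\,\cdot\mid\omega)$.

\begin{lemma}\label{lem:couple}
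For $k\le\rho^{-A-1}$, the laws of $(\omega,Y_0,\dots,Y_k)$ under $\bP_*$ and under $\tP$ are at total variation distance $O(\rho^2)$.
\end{lemma}

\begin{proof}
By Kac's lemma and $\bP(\cS)\asymp1$, the windows $Y_{-k},\dots,Y_k$ lie within $(c_{-n},\dots,c_n)$, except with $\bP_*$-probability $O(k/n)$. Let $i\le k$. By Proposition~\ref{prop:markov}, resampling $Y_1$ from $P(Y_0,\cdot)$ changes the law of $(\omega,Y_{-i},\dots,Y_1)$ by $O(k/n)$. By stationarity, the total error after $k$ steps is $O(k^2/n)=O(\rho^2)$.
\end{proof}

Let $\Delta(U,U')$ be the shortest vector on the torus from the middle letter of $U$ to that of $U'$, if its length is at most $2\rho^{-\beta}$. Otherwise put $\Delta(U,U')=0$. Define $S_k$ and $z_i$ by
\[
S_k=\sum_{i=0}^{k-1}\Delta(Y_i,Y_{i+1}),\qquad Y_i\in\cW_{z_i}.
\]
Let $U^*$ be the reverse of $U$. By time reversal, $(Y_0,Y_1)$ and $(Y_1^*,Y_0^*)$ have the same law given $\omega$. For the Markov chain, the same then holds for $(Y_0,\dots,Y_k)$ and $(Y_k^*,\dots,Y_0^*)$. In particular, for every function $\psi$ on $\Z^d/L\Z^d$,
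\begin{equation}\label{eq:reverse}
E_\omega[S_k\psi(z_0)]=\tfrac12E_\omega\big[S_k(\psi(z_0)-\psi(z_k))\big].
\end{equation}

\subsection{A local Poincar\'e inequality}

For a function $g$ on zigzag windows, let $\cE(g)=E_\omega(g(Y_1)-g(Y_0))^2$, and let $\bar g(z)$ be the arithmetic mean of $g$ over $\cW_z$.

\begin{lemma}\label{lem:poincare}
For every good $\omega$ and every $g$,
\[
E_\omega\big(g(Y_0)-\bar g(z_0)\big)^2+L^{-d}\sum_{|z-z'|=1}\big(\bar g(z)-\bar g(z')\big)^2\ll\cE(g).
\]
\end{lemma}

\begin{proof}
We use the method of canonical paths~\cite{DS}. For a zigzag $w$ with $2N+3$ letters, let $\nabla g(w)$ be the difference of $g$ between its last and first windows. Two zigzag indices cannot be adjacent. So Lemma~\ref{lem:cyl}(a) gives
\begin{equation}\label{eq:energy}
\cE(g)\gg L^{-d}\lambda^{-2N-3}\sum_w|\nabla g(w)|^2 .
\end{equation}

Let $U\in\cW_z$ and $U'\in\cW_{z'}$ with $|z-z'|\le1$. The last letter $a_0$ of $U$ is at bounded distance from the first letter $a_J$ of $U'$. Here $J$ is a constant, large enough that the segment between them splits into $J$ equal parts of length at most $\kappa/100$. Choose isolated centres $a_1,\dots,a_{J-1}$ within $\kappa/200$ of the division points. Between $a_i$ and $a_{i+1}$, insert a centre of $\Ball(a_i+\kappa e_1,\kappa/20)$ that is linked to both. By (G5), and since $0.7+0.7>1.1$, each of these choices can be made in $\gg\lambda$ ways. We obtain $\gg\lambda^{2J-1}$ zigzags with $4N+2J+1$ letters that begin with $U$ and end with $U'$.

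Along each of them, $g(U')-g(U)$ is a sum of boundedly many terms $\nabla g(w)$. By (G1), a given $w$ occurs in $O(\lambda^{2N+2J-2})$ zigzags of this length. The Cauchy--Schwarz inequality yields
\[
\lambda^{-4N-2}\sum_{U\in\cW_z}\sum_{U'\in\cW_{z'}}(g(U)-g(U'))^2\ll\lambda^{-2N-3}\sum_w|\nabla g(w)|^2,
\]
where the last sum is over $w$ at bounded distance from $z$. Now sum over $z,z'$ and use~\eqref{eq:energy}. By Lemma~\ref{lem:cyl}(a), the terms with $z'=z$ control the first quantity in the statement, and the others control the second.
\end{proof}

\subsection{The chain over a bounded number of steps}

Let $H_{k,R}$ be the event that the middle letters of $Y_i$ and $Y_{i+1}$ are at distance at most $R$ for all $0\le i<k$. For $e\in\Z^d$, put
\[
m_\omega(z,e)=L^dE_\omega\big[S_k\,1_{H_{k,R}}\,1_{\{z_0=z,\ z_k=z+e\}}\big].
\]
The next lemma contains all that we need from the Boltzmann--Grad limit. It is proved in Appendix~\ref{app:kinetic}.

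\begin{lemma}\label{lem:kinetic}
There are $p\in(0,1)$ and a process $(S_i^\circ)_{i\ge0}$, both independent of $\rho$, such that $k^{-1/2}S^\circ_{\lfloor kt\rfloor}$ converges in law to $p^{-1/2}\sigma W(t)$ as a process when $k\to\infty$. Moreover, the following holds as $\rho\to0$.
\begin{itemize}
\item[(a)] For fixed $k$, $(S_i)_{i\le k}$ converges in law under $\tP$ to $(S_i^\circ)_{i\le k}$. Also
\[
\limsup_{\rho\to0}\tE|S_k|^4\le Ck^2,\qquad
\lim_{R\to\infty}\limsup_{\rho\to0}\tP(H_{k,R}^c)=0,
\]
with $C$ independent of $k$.
\item[(b)] For fixed $k,R,e$ there is a vector $m(e)$ such that $\sup_z\tE|m_\omega(z,e)-m(e)|^2\to0$.
\item[(c)] We have $\bE_*\min(D,\rho^{-\beta})^4\ll1$. If $i=i(\rho)\to\infty$, then $\bE_*|t_i/i-1/p|\to0$.
\end{itemize}
\end{lemma}

\section{Martingale approximation}\label{sec:mart}

In this section $\|\cdot\|$ is the norm of $L^2(\tP)$, and $\|\cdot\|_\omega$ is the corresponding norm given $\omega$. The estimate below holds for all $i$ at once. This is what carries information from bounded times to long times.

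\begin{prop}\label{prop:mart}
There is a constant $C$ such that, for every $k\ge1$ and all $\rho\le\rho_0(k)$,
\[
S_i=M_i+u(Y_0)-u(Y_i)+Z_i\qquad(i\ge0).
\]
Here $(M_i)$ is a $\tP$-martingale with stationary increments for the filtration generated by $\omega,Y_0,\dots,Y_i$, the function $u$ depends on $\omega$, and
\[
\|u(Y_0)\|\le C\sqrt k,\qquad\Big\|\max_{j\le i}|Z_j|\Big\|\le C\sqrt{i/k}\qquad(i\ge1).
\]
\end{prop}

\begin{proof}
Put
\[
b(U)=\frac1kE_\omega[S_k\mid Y_0=U],\qquad
u(U)=\frac1k\sum_{j=1}^{k-1}E_\omega[S_j\mid Y_0=U],\qquad
Z_i=\sum_{j=0}^{i-1}b(Y_j).
\]
Then $(I-P)u=E_\omega[S_1\mid Y_0=\cdot\,]-b$. So the process $M$ defined by the decomposition is a martingale. The bound on $u$ follows from Lemma~\ref{lem:kinetic}(a).

{\bf Estimating the drift $b$.} Let $\vartheta(\omega)$ be the smallest number such that
\[
|E_\omega[b(Y_0)g(Y_0)]|\le\vartheta(\omega)\,\cE(g)^{1/2}\qquad\text{for all }g.
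\]
We show that $\limsup_{\rho\to0}\|\vartheta\|\le Ck^{-1/2}$. By~\eqref{eq:reverse},
\begin{align*}
kE_\omega[b(Y_0)g(Y_0)]
={}&E_\omega\big[S_k(g(Y_0)-\bar g(z_0))\big]
+\tfrac12E_\omega\big[S_k1_{H_{k,R}^c}(\bar g(z_0)-\bar g(z_k))\big]\\
&+\tfrac12\sum_{|e|\le kR+d}L^{-d}\sum_zm_\omega(z,e)\big(\bar g(z)-\bar g(z+e)\big).
\end{align*}
In the last term we may replace $m_\omega(z,e)$ by $m_\omega(z,e)-m(e)$, because $\sum_z(\bar g(z)-\bar g(z+e))=0$ on the torus. For the middle term, Lemma~\ref{lem:poincare} and the triangle inequality give $\|\bar g(z_0)-\bar g(z_k)\|_\omega\ll k\,\cE(g)^{1/2}$. Applying the Cauchy--Schwarz inequality and Lemma~\ref{lem:poincare} to each term, we obtain
\[
k\vartheta(\omega)\ll\|S_k\|_\omega+k\|S_k1_{H_{k,R}^c}\|_\omega
+\sum_{|e|\le kR+d}|e|\Big(L^{-d}\sum_z|m_\omega(z,e)-m(e)|^2\Big)^{1/2}.
\]
The implied constant does not depend on $k$ or $R$. Take $L^2$ norms in $\omega$, let $\rho\to0$, and then let $R\to\infty$. By Lemma~\ref{lem:kinetic}(a,b), only the first term survives, and it is $O(\sqrt k)$.

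{\bf Estimating $Z$.} We use the forward--backward martingale decomposition~\cite{LZ,SVY}, for each coordinate of $b$. Let $P^*$ be the transition matrix of the time-reversed chain. The operator $2I-P-P^*$ is symmetric with respect to the stationary law, and its quadratic form is $\cE$. As $\vartheta<\infty$, the function $b$ is orthogonal to its kernel. So $b=(2I-P-P^*)g$ for some $g$. Since $\cE(g)=E_\omega[b(Y_0)g(Y_0)]$, we have $\cE(g)\le\vartheta^2$. Now
\begin{align*}
Z_i={}&\sum_{j<i}\big(g(Y_{j+1})-Pg(Y_j)\big)+\sum_{j<i}\big(g(Y_j)-P^*g(Y_{j+1})\big)\\
&+(g-P^*g)(Y_0)-(g-P^*g)(Y_i).
\end{align*}
The first sum consists of martingale differences, and the second of martingale differences in reversed time. Every summand, and each boundary term, has norm $\|\cdot\|_\omega$ at most $\cE(g)^{1/2}$. By Doob's inequality, $\|\max_{j\le i}|Z_j|\|_\omega\ll\vartheta(\omega)\sqrt i$.
\end{proof}

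\section{Limit theorems as $\rho\to0$}\label{sec:limit}

Throughout this section $\rho\to0$, $T\to\infty$ and $T\le\rho^{-A}$. Weak convergence on $C([0,1],\R^d)$ is determined by countably many bounded Lipschitz functions. So in Theorem~\ref{thm:main} we may assume that $F$ is bounded and Lipschitz, and that $EF(\sigma W)=0$. Let $\Gamma^T$ be the polygonal path with $\Gamma^T(i/(pT))=T^{-1/2}S_i$.

\begin{prop}\label{prop:wip}
If $\Psi=\Psi_\rho(\omega,Y_0)$ is bounded uniformly in $\rho$, then $\tE[\Psi\,F(\Gamma^T)]\to0$.
\end{prop}

\begin{proof}
Put $K=k^2$, and let $k=k(\rho)\to\infty$ so slowly that:
\begin{itemize}
\item $K\le T^{1/10}$, and Proposition~\ref{prop:mart} applies;
\item $\tE|S_K|^4\ll K^2$;
\item the laws of $(S_i)_{i\le kK}$ and $(S_i^\circ)_{i\le kK}$ are at Prokhorov distance at most $1/k$.
\end{itemize}
This is possible by Lemma~\ref{lem:kinetic}(a).

The variables $\xi_i=K^{-1/2}(M_{(i+1)K}-M_{iK})$ are stationary martingale differences. By Proposition~\ref{prop:mart}, they differ from $K^{-1/2}(S_{(i+1)K}-S_{iK})$ by $O(k^{-1/2})$ in $L^2$. Hence $|\xi_0|^2$ is uniformly integrable as $\rho\to0$. Also, any fixed number of the $\xi_i$ converge jointly to independent centred Gaussian vectors with covariance $p^{-1}\sigma^2I$. Therefore
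\[
\lim_{r\to\infty}\limsup_{\rho\to0}\tE\Big|\frac1r\sum_{i<r}\xi_i\xi_i^\top-\frac{\sigma^2}pI\Big|=0 .
\]
By stationarity and the triangle inequality, this expectation also tends to zero for every choice of $r=r(\rho)\to\infty$. Uniform integrability gives $r^{-1}\tE\max_{i<r}|\xi_i|^2\to0$ as well.

We now use the martingale invariance principle~\cite[Theorem 7.1.4]{EK}. It states that martingales started at zero converge to a Brownian motion with covariance $\Sigma$ if their largest jump on bounded intervals tends to zero in $L^1$ and their quadratic covariation at each time $t$ tends to $t\Sigma$ in probability. So $t\mapsto T^{-1/2}M_{K\lfloor pTt/K\rfloor}$ converges to $\sigma W$.

This process is uniformly close to $\Gamma^T$ in probability. Indeed, Proposition~\ref{prop:mart} gives
\[
\Big\|\max_{i\le T/K}|S_{iK}-M_{iK}|\Big\|\ll\sqrt{T/k}+\sqrt{T/K}\,\sqrt k=o(\sqrt T).
\]
Moreover $\tE|S_1|^4\ll1$, so with probability tending to one the first $2T$ increments of $S$ have length at most $T^{1/3}$. Then $S$ varies by at most $KT^{1/3}=o(\sqrt T)$ within each block.

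All of this remains valid if $\tP$ is multiplied by a uniformly bounded probability density that depends only on $(\omega,Y_0)$. The function $\Psi$ is a linear combination, with bounded coefficients, of two such densities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
{\bf The orbit started at a zigzag.} By Lemma~\ref{lem:couple} and Proposition~\ref{prop:wip}, $\Gamma^T$ converges in law to $\sigma W$ under $\bP_*$. Consider the first $2T$ pieces of orbit between consecutive zigzag indices. By Proposition~\ref{prop:tail} and Lemma~\ref{lem:kinetic}(c), with probability tending to one they all have diameter at most $\min(\rho^{-\beta},T^{1/3})$. On this event $S_i$ is the true displacement of the middle letter. By Lemma~\ref{lem:kinetic}(c) and monotonicity of $t_i$, we also have $\max_{i\le2T}|t_i-i/p|=o(T)$ in probability. Hence
\begin{equation}\label{eq:XGamma}
\sup_{t\le1}|X^T_{q_0,v_0}(t)-\Gamma^T(t)|\to0\qquad\text{in }\bP_*\text{-probability}.
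\end{equation}

Let $\Psi$ be a uniformly bounded function of $(\omega,c_{-n},\dots,c_N)$. Up to an event of probability $O(T/n)$, the path $\Gamma^T$ is a function of $(\omega,c_{-N},\dots,c_n)$. By Proposition~\ref{prop:markov}, replacing $\Psi$ by its conditional expectation given $(\omega,Y_0)$ changes $\bE_*[\Psi F(\Gamma^T)]$ by $o(1)$. Lemma~\ref{lem:couple}, Proposition~\ref{prop:wip} and~\eqref{eq:XGamma} now give
\begin{equation}\label{eq:past}
\bE_*[\Psi\,F(X^T_{q_0,v_0})]\to0 .
\end{equation}

{\bf The initial density $f$.} For $z\in\Z^d/L\Z^d$, put
\[
G_z(\omega)=\int F(X^T_{q,v})f(q-z,v)\,dq\,dv,\qquad
\psi_\omega(q,v)=\sum_z\operatorname{sign}(G_z(\omega))\,f(q-z,v).
\]
We must show that $\E|G_0|\to0$. As $f$ is continuous with compact support, the functions $\psi_\omega$ are uniformly bounded and equicontinuous. By translation invariance,
\[
\E|G_0|=\E\,L^{-d}\int\psi_\omega(q,v)F(X^T_{q,v})\,dq\,dv,
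\]
where $q$ ranges over the torus. Covered points $q$ and bad configurations contribute $O(\rho)$. Write the remaining points as $(q,v)=(q_0+tv_0,v_0)$ with $0\le t<\tau_0$, so that $L^{-d}dq\,dv=d\mu_\omega\,dt$.

Under $\bP$, the law of $\tau_0$ converges to the exponential law of mean one (Lemma~\ref{lem:gallavotti}), and $\int\tau_0\,d\bP\le1$. So $\tau_0$ is uniformly integrable. Shifting the starting time by $t$ changes $X^T$ by at most $2t/\sqrt T$. Consequently
\[
\E|G_0|=\int\Phi\,F(X^T_{q_0,v_0})\,d\bP+o(1),\qquad
\Phi=\int_0^{\tau_0}\psi_\omega(q_0+tv_0,v_0)\,dt .
\]
Replace the flight in the definition of $\Phi$ by the segment $[c_0,c_1]$, and truncate at a large fixed level. With an arbitrarily small error in $L^1(\bP)$, this turns $\Phi$ into a bounded function of $(\omega,c_0,c_1)$.

The first non-negative zigzag index is tight as $\rho\to0$ (Appendix~\ref{app:kinetic}). So it suffices to treat the event that it equals a fixed $j$. This event is determined by $\omega,c_{-N},\dots,c_{j+N}$. We may replace $X^T_{q_0,v_0}$ by $X^T_{q_j,v_j}$, since $\tau_0+\dots+\tau_{j-1}$ is tight. After shifting indices by $j$, the integral is $\bP(\cS)$ times an expression of the form~\eqref{eq:past}. It therefore tends to zero.
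\end{proof}

\begin{corollary}\label{cor:main}
Let $\rho\to0$ and $T\to\infty$ with $T\le\rho^{-A}$.
\begin{itemize}
\item[(a)] Under $\P(d\omega)\,dv$, the path $X^T_{0,v}$ converges in law to $\sigma W$.
\item[(b)] Let $\varphi,\psi$ be continuous with compact support in $\R^d$, and let $t\in[0,1]$. Then
\[
\int\varphi(x)\,\psi\big(T^{-1/2}X_{\sqrt Tx,v}(Tt)\big)\,dx\,dv\to\int u(t,x)\psi(x)\,dx\qquad\text{in }L^1(\P),
\]
where $u$ is the bounded solution of the heat equation $\partial_tu=\frac{d+1}{4d}\nabla^2u$, $u(0,\cdot)=\varphi$.
\end{itemize}
Moreover, there is a function $M(\rho)$ with $\log M(\rho)/\log(1/\rho)\to\infty$ such that Theorem~\ref{thm:main}, (a) and (b) hold for $T\to\infty$ with $T\le M(\rho)$.
\end{corollary}

\begin{proof}
For (a), take $f$ independent of $v$ and use translation invariance of $\P$.

For (b), replace $x$ by $x+q/\sqrt T$ and average over $q\in[0,1]^d$. Up to $o(1)$, the integrand becomes $\varphi(x)\psi(x+X^T_{\sqrt Tx+q,v}(t))$. For each $x$, apply Theorem~\ref{thm:main} to the translated configuration, and then use dominated convergence.

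For the last statement, fix a sequence of pairs $(f,F)$ that combines a dense set of densities with a convergence determining set of functions. By Theorem~\ref{thm:main} there are $\rho_k\downarrow0$ such that the error for the first $k$ pairs is at most $1/k$ whenever $\rho\le\rho_k$ and $\rho^{-1}\le T\le\rho^{-k}$. Put $M(\rho)=\rho^{-k}$ for $\rho_{k+1}<\rho\le\rho_k$.
\end{proof}

\appendix

\section{Estimates on Poisson configurations}\label{app:good}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
It is enough to check the properties, with slightly better constants, for a net of $\rho^{-O(1)}$ balls and segments. So a failure probability $e^{-c\ell}$ for each ball or segment suffices. Poisson tail bounds give this for (G1). They also show that each ball $Z$ in (G5) contains between $0.95\lambda|Z|$ and $1.05\lambda|Z|$ centres. For (G4), a cylinder of length $\ell/2$ and radius $\rho/4$ is empty with probability $e^{-c\ell}$.

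For (G3), the expected number of sets of $M_0+1$ centres with diameter at most $2\ell\delta$ is at most $\lambda L^d(C\ell^d\rho^{1/2})^{M_0}$. This is below $\rho^2$ when $M_0$ is large.

For (G2), partition space into cubes of side $\asymp\delta$. A cube contains a non-isolated centre with probability $O((\lambda\delta^d)^2)=O(\rho)$. The cubes split into boundedly many classes, within each of which these events are independent. By Chernoff's bound, a given ball of radius $2$ meets $O(\rho\delta^{-d})=O(\lambda\rho^{1/2})$ such cubes, except with probability $e^{-c\ell}$. Each cube contains at most $M_0$ centres, and (G2) follows. Since $\rho^{1/3}=o(|Z|)$, so does the first sentence of (G5).

It remains to count linked centres. By the Mecke formula we may fix $a$, at the cost of a factor $\lambda L^d$, and consider a Poisson process outside $\Ball(a,\delta)$. Let $Z$ have radius $r$. The \emph{shadow} of a centre $c$ is the set of $b\in Z$ with $|b-a|>|c-a|$ and $\dist(c,[a,b])\le3\rho$. An isolated centre of $Z$ that is not linked to $a$ lies in a shadow.

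Each shadow has volume at most $C(\rho/(\delta r))^{d-1}|Z|\le\rho^{1/(3d)}|Z|$. By Fubini's theorem, the expected sum of these volumes is at most $C\kappa|Z|$, where $C$ depends only on $d$. Fix $\kappa$ with $C\kappa\le1/20$. By Chernoff's bound, the sum is at most $|Z|/10$, except with probability $\exp(-c\rho^{-1/(3d)})$.

Now reveal the centres in order of increasing distance from $a$. Whether a location is shadowed is known before it is examined. So the number of shadowed centres is the value of a Poisson counting process of rate $\lambda$ at a time equal to the shadowed volume. At time $|Z|/10$ this process is at most $0.15\lambda|Z|$, except with probability $e^{-c\lambda|Z|}$. This proves (G5).
\end{proof}

\section{Comparison with the flight process}\label{app:kinetic}

Let $(\tau_j,v_j)_{j\in\Z}$ be the stationary flight process. Give it marks $\chi_j\in\{0,1\}$ that are conditionally independent, with $\chi_j=1$ having probability $\exp(-(3^{d-1}-1)\tau_j)$. For the billiard, let $\chi_j$ be the indicator that $c_j$ and $c_{j+1}$ are linked. Let $\mu_{\omega,z}$ be $L^d$ times the restriction of $\mu_\omega$ to $\{c_0\in z+[0,1)^d\}$.

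The next lemma is Gallavotti's computation~\cite{Ga}, with marks and an error term. The use of several particles to obtain quenched information is as in~\cite{BBS,To}.

\begin{lemma}\label{lem:gallavotti}
Under $\E[1_{\{\omega\text{ good}\}}\mu_{\omega,z}]$, the law of $\big(c_0,(\tau_j,v_j,\chi_j)_{|j|\le\ell^2}\big)$ is within $O(\rho^{1/3})$, in total variation, of the law of a uniform point of $z+[0,1)^d$ and an independent marked flight process. Under $\E[1_{\{\omega\text{ good}\}}\mu_{\omega,z}\otimes\mu_{\omega,z}]$ the same holds with two independent copies.
\end{lemma}

\begin{proof}
The mass of $\mu_{\omega,z}$ is at most $\lambda^{-1}$ times a Poisson variable of mean $\lambda$. By the Cauchy--Schwarz inequality, we may drop the condition that $\omega$ is good, with an error $O(\rho^{1/2})$.

Call a path, or a pair of paths, \emph{generic} if
\begin{itemize}
\item all flights are shorter than $\ell$;
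\item every vertex is at distance more than $3\delta$ from every flight of which it is not an endpoint;
\item the velocities $v,v'$ of any two different flights satisfy $|v\pm v'|\ge\rho^{1/2}$.
\end{itemize}
For the flight process and $i<j$, we have $|q_j-q_i|\le\sqrt\delta$ with probability at most $2\sqrt\delta$. Otherwise flight $j$ approaches $q_i$ within $3\delta$ only if $v_j$ lies in a cap of radius $O(\sqrt\delta)$. Earlier flights are handled by reversibility, and flights of the other path by the uniform starting point. As $\delta\le\rho^{3/4}$, the flight process fails to be generic with probability $O(\ell^4\rho^{3/8})$.

The balls prescribed by a generic path do not obstruct it. By the Mecke formula and~\eqref{eq:db}, its density for the billiard is therefore that of the flight process, with $\exp(-\sum\tau_j)$ replaced by $\exp(-\lambda|V|)$. Here $V$ is the $\rho$-neighbourhood of the path. Given the path, the other centres form a Poisson process outside $V$.

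The $4\rho$-neighbourhoods of two different flights intersect in volume $O(\rho^{d-1/2})$. Hence $\lambda|V|=\sum\tau_j+O(\ell^4\rho^{1/2})$. All the prescribed centres are isolated, except with probability $O(\ell^2\rho^{1/2})$. In that case $\chi_j=1$ exactly when the part of the $3\rho$-neighbourhood of $[c_j,c_{j+1}]$ outside $V$ contains no other centre. After removing sets of volume $O(\ell^2\rho^{d-1/2})$, these regions are disjoint. Their volumes, multiplied by $\lambda$, equal $(3^{d-1}-1)\tau_j+O(\ell^2\rho^{1/2})$.

So the two laws agree on generic paths up to $O(\rho^{1/3})$. The billiard measure has total mass at most $1$, or at most $1+1/\lambda$ for two particles. Hence it also gives mass $O(\rho^{1/3})$ to the remaining paths.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:kinetic}]
{\bf The limit process.} Call $j$ a zigzag index of the flight process if $\chi_i=1$ and $\tau_iv_i\in(-1)^{i-j+N}\cC$ for $j-N\le i<j+N$. Let $p>0$ be the probability of this event. The two-step kernel $\vs^2$ has a density that is bounded below. Therefore the marked process is ergodic, and given its past up to index $j$, the index $j+N+2$ is a zigzag index with probability bounded below. So the $k$-th positive zigzag index $j_k^\circ$ has exponential tails, and $E(j_k^\circ)^2\ll k^2$.

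Condition on $0$ being a zigzag index, and let $S_k^\circ$ and $t_k^\circ$ be the displacement and the time at index $j_k^\circ$. By Kac's formula and the ergodic theorem, $Et_k^\circ=k/p$, and both $j_k^\circ/k$ and $t_k^\circ/k$ tend to $1/p$ almost surely and in $L^1$.

The impact parameter is uniform in a ball of dimension $d-1$. So $E\cos^2\phi=2/(d+1)$ and $E[v_{j+1}\mid v_j]=\frac{d-3}{d+1}v_j$. Hence, for the unconditioned process, $q_j+\frac{d+1}4v_j$ is a martingale. Its increments are stationary, have bounded conditional fourth moments, and have covariance
\[
\frac1d\Big(1+\frac{(d+1)^2-(d-3)^2}{16}\Big)I=\frac{d+1}{2d}\,I=\sigma^2I .
\]
The conditioning involves only finitely many flights and has positive probability. So the martingale invariance principle and a time change give the stated limit of $S^\circ$. Burkholder's inequality at the stopping time $j_k^\circ+N$ gives $E|S_k^\circ|^4\ll k^2$.

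{\bf Proof of (a) and (c).} In the billiard, $|c_{j+1}-c_j-\tau_jv_j|\le2\rho$. In the flight process, the probability that some $\tau_jv_j$ with $|j|\le\ell^2$ lies within $2\rho$ of the boundary of $\pm\cC$ is $O(\ell^2\rho)$. By Lemma~\ref{lem:gallavotti}, for fixed $k$ the billiard and the flight process can therefore be coupled so that their flights and zigzag indices agree up to index $j_k^\circ$, except on a set of measure $O(\rho^{1/3})$. In particular $\bP(\cS)\to p$, and the first non-negative zigzag index is tight.

The variables $|S_k|$ and $\min(D,\rho^{-\beta})$ are at most $2k\rho^{-\beta}$. Since $4\beta<1/3$, the exceptional set contributes $o(1)$ to their fourth moments. Together with Lemma~\ref{lem:couple}, this proves (a) and the first part of (c).

By Kac's formula, $\bE_*t_k\le k/\bP(\cS)\to Et_k^\circ$. As $t_k$ converges in law to $t_k^\circ$, it is uniformly integrable. Hence $\bE_*|t_k/k-1/p|\to E|t_k^\circ/k-1/p|$, which is small for large $k$. Splitting $t_i$ into blocks of $k$ steps and using stationarity completes the proof of (c).

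{\bf Proof of (b).} Let $\psi=1_{\cS}\,S_k1_{H_{k,R}}1_{\{z_k=z_0+e\}}$, regarded as a bounded function of the billiard orbit. By both parts of Lemma~\ref{lem:gallavotti} and the coupling above, the mean of $\mu_{\omega,z}(\psi)$ on good configurations converges, and its variance tends to zero. The same holds for $\mu_{\omega,z}(\cS)$. Averaging over $z$ shows that $\mu_\omega(\cS)\to p$ in probability. Hence $\mu_{\omega,z}(\psi)/\mu_\omega(\cS)$ converges in probability to a constant $m(e)$.

This ratio is $m_\omega(z,e)$ computed for the billiard instead of the Markov chain. By Lemma~\ref{lem:couple}, the difference between the two tends to zero in $L^1$, on average over $z$. By translation invariance its law does not depend on $z$. Finally, Lemma~\ref{lem:cyl}(a) shows that $|m_\omega(z,e)|\ll kR$, and that the law of $\omega$ under $\tP$ has bounded density with respect to $\P$. So the convergence holds in $L^2(\tP)$.
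\end{proof}

\end{document}
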